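\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\U}{\mathrm{U}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Orb}{\mathrm{Orb}}\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Kl}{\mathrm{Kl}}\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hgt}{\mathrm{ht}}\newcommand{\red}{\mathrm{red}}
\newcommand{\gr}{\mathrm{gr}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\BV}{\mathbb V}\newcommand{\BE}{\mathbb E}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}\newcommand{\CV}{\mathcal V}
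\newcommand{\CW}{\mathcal W}\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}\newcommand{\bn}{\mathbf n}
\newcommand{\fl}{\mathfrak l}\newcommand{\fh}{\mathfrak h}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Twisted AFL for spherical functions]{The twisted arithmetic fundamental lemma for all spherical functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Z.~Zhang's twisted arithmetic fundamental lemma from the unit element to the whole spherical Hecke algebra. More generally, we prove a homogeneous identity for an arbitrary pair of spherical functions on hermitian matrices, in every rank and every residue characteristic. The proof is local. It rests on a Fourier duality between the two kinds of mirabolic special cycles and on an arithmetic form of Rankin--Selberg unfolding.
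\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hecke operators and the twisted arithmetic fundamental lemma}

An arithmetic fundamental lemma (AFL) expresses intersection numbers on a Rapoport--Zink space as derivatives of orbital integrals. The AFL of \cite{WZ21,MZ,Z25} concerns the unit element of a Hecke algebra. Li--Rapoport--Zhang \cite{LRZ} conjectured an extension to the spherical Hecke algebras of unitary groups and proved it for $\U(1)\times\U(2)$. Howard \cite{Ho} has conjectured a similar extension of the Kudla--Rapoport formula. We treat the corresponding problem for the twisted AFL, where the Hecke algebra is that of a general linear group.

Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, with character $\eta$, and let $q$ be the residue cardinality of $F_0$. Let $\BV$ be the non-split hermitian space of dimension $n$. The unitary Rapoport--Zink space $\CN_n$ of signature $(n-1,1)$ embeds into the general linear one, denoted $\CN$; we allow framings of all heights. For $p$ odd, Z.~Zhang's twisted AFL \cite{Z24} computes the intersection of a translate $g\CN_n$, $g\in\GL(\BV)$, with the Kudla--Rapoport divisor $\CN_n\cap\CZ(u)$. The answer involves the derivative $\partial\Orb$ at $s=0$ of
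\[
\Orb((\gamma,u'),\varphi',s)=\eta(\det(\gamma^iu_1)_{i=0}^{n-1})\int\varphi'(y^{-1}\gamma y)\,1_{L'}(y^{-1}u_1,u_2y)\,\eta(\det y)|\det y|^s\,dy.
\]
Here $y$ runs over $\GL_n(F_0)$, $u'=(u_1,u_2)$ consists of a column and a row vector, $L'$ is the standard lattice, and in \cite{Z24} the function $\varphi'$ is the unit element.

Let $\BC:\CH\to\CH'$ be base change between the spherical Hecke algebras of $\GL_n(F)$ and $\GL_n(F_0)$. Leslie \cite{Le} proved the fundamental lemma for these integrals with $\varphi'=\BC(\varphi)$. Our first theorem is its arithmetic counterpart. Let $\mathbb T_\varphi(g\CN_n)$ be the flat closure of the Hecke translate of the generic fiber of $g\CN_n$.

\begin{theorem}[Twisted AFL for the Hecke algebra]\label{A}
Let $p$ be any prime, $n\ge1$ and $\varphi\in\CH$. If $(gg^*,u)$ is regular semi-simple and matches $(\gamma,u')$, then
\[
\partial\Orb((\gamma,u'),\BC(\varphi))=-\big(\mathbb T_\varphi(g\CN_n)\cdot\CN_n\cdot\CZ(u)\big)\log q .
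\]
\end{theorem}

\subsection{The homogeneous twisted AFL}

Hecke translates of $\CN_n$ reach only some of the natural cycles on $\CN$. We therefore allow polarizations of arbitrary type, in both factors.

Let $K$ be $F$ or $F_0\times F_0$, and let $X_n$ be the set of invertible hermitian matrices over $K$. In the split case $X_n=\GL_n(F_0)$. Denote the space of compactly supported $\GL_n(O_K)$-invariant functions on $X_n$ by $\CM$ if $K=F$, and by $\CM'$ otherwise. Let $\one$ be the indicator function of the unimodular forms. We say $\phi$ has \emph{degree} $m$ if it is supported on $v(\det h)=m$. Put
\[
\phi(h|\Lambda)=\phi(y^*hy)\ \text{ for }\Lambda=yO_K^n,\qquad(\varphi*\phi)(h)=\int\varphi(y)\phi(y^*hy)\,dy.
\]
In the split case the two factors of $\GL_n(K)$ give the same action of $\CH'$, and $\CM'$ is free on $\one$.

Let $N\subset\GL_n(K)$ be the upper unitriangular group and $\psi_0$ its standard unramified generic character. For $\beta=\mathrm{diag}(\beta_1,\dots,\beta_n)\in X_n$, put
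\[
\Kl(\phi;\beta)=\int_N\phi(\nu^*\beta\nu)\psi_0(\nu)\,d\nu,\qquad\omega(\beta)=\prod_i\eta(\beta_i)^{n-i}.
\]
There is a unique bijection $\CM\to\CM'$, $\phi\mapsto\phi'$, with $\Kl(\phi;\beta)=\omega(\beta)\Kl(\phi';\beta)$. It sends $\varphi*\one$ to $\BC(\varphi)*\one$ (Theorem \ref{JO}).

For $(h_0,h_1,u)\in X_n\times X_n\times K^n$, put $A=h_1^{-1}h_0$ and $\Delta(u)=\det(u,Au,\dots,A^{n-1}u)$. The triple is \emph{regular} if $\Delta(u)\in K^\times$. Two regular triples \emph{match} if they have the same $\mathrm{charpol}(A)$ and the same numbers $h_0(A^iu,u)$. Matching identifies the regular $\GL_n(K)$-orbits for the two choices of $K$ \cite[\S3]{Z24}. For $\phi_0,\phi_1\in\CM$ of degrees $m_0,m_1$ and a regular split triple, define
\[
\Orb(h_0,h_1,u;\phi'_0,\phi'_1,s)=(-1)^{(n-1)m_1}\sum_{\Lambda\ni u}\phi_0'(h_0|\Lambda)\phi_1'(h_1|\Lambda)\,\chi_s\Big(\frac{\Delta(u)}{\det\Lambda}\Big).
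\]
Here $\Lambda$ runs over $O_K$-lattices and $\chi_s(t_1,t_2)=\eta(t_1)|t_2/t_1|^{s/2}$.

A hermitian form $h$ on $\BV=F^n$ is a quasi-polarization of the framing object. On the generic fiber of $\CN$, take the locus where $h$ lifts up to isogeny, and give it the multiplicity $\phi(h|T)$, where $T$ is the Tate module. Let $\CN(h,\phi)$ be the flat closure of this cycle (\S\ref{weighted}). With $\CZ(u)\subset\CN$ the mirabolic special cycle of \cite{Z24}, put
\[
\Int(h_0,h_1,u;\phi_0,\phi_1)=\chi\big(\CN,\ \CO_{\CN(h_0,\phi_0)}\otimes^{\mathbb L}\CO_{\CN(h_1,\phi_1)}\otimes^{\mathbb L}\CO_{\CZ(u)}\big).
\]

\begin{theorem}[Homogeneous twisted AFL]\label{B}
Let $p$ be any prime, $n\geq 1$, and let $\phi_0,\phi_1\in\CM$ have degrees $m_0,m_1$. Let $(h_0,h_1,u)$ be a regular triple over $F$ with $v(\det h_0)\not\equiv m_0\pmod 2$, matching $(h_0',h_1',u')$. Then
\[
\partial\Orb(h_0',h_1',u';\phi_0',\phi_1')=-\Int(h_0,h_1,u;\phi_0,\phi_1)\log q .
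\]
\end{theorem}

For the other parity $\CN(h_0,\phi_0)$ is empty, and the relevant identity is a fundamental lemma (Corollary \ref{FL}).

Theorem \ref{A} is the case $\phi_0=\one$, $\phi_1=\varphi*\one$, $h_1=h_0(g^{-1}\cdot,g^{-1}\cdot)$. Indeed, then $A=gg^*$, $\CN(h_1,\phi_1)=\mathbb T_\varphi(g\CN_n)$ and $\phi_1'(\gamma^{-1})=\BC(\varphi)(\gamma)$. The two orbital integrals differ by a power of $q^{s/2}$, which is harmless because they vanish at $s=0$. The theorem of \cite{Z24} is the case $\phi_0=\phi_1=\one$ with $p$ odd. Its proof is global, and we do not use it.

\subsection{Local modularity and arithmetic unfolding}

Li--Zhang \cite{LZ} found that the intersection numbers of a vertical curve in $\CN_n$ with Kudla--Rapoport divisors form an eigenfunction of the Fourier transform. We prove a version on $\CN$ which exchanges the two kinds of mirabolic cycles, and extend it to horizontal CM curves (Theorem \ref{mod}). The horizontal case has a correction term, the valuation of a point of a one-dimensional formal group. The same term appears when one differentiates W.~Zhang's compatibility of transfer with the Fourier transform \cite{WZ14}.

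We then follow the pattern of Rankin--Selberg unfolding \cite{JPSS}. After $n$ Fourier transforms, the orbital integral becomes a sum of products of Kloosterman integrals, and $\CN(h_0,\phi_0)\cdot\CZ(u)$ becomes a combination of components of $\CN_\red$. At that point both sides are $\CH'$-linear in $\phi_1'$. This reduces Theorem \ref{B} to the unit element, where we use the uncertainty principle in the manner of Beuzart-Plessis \cite{BP}.

\subsection{An example and further questions}

Let $\phi$ be the indicator function of the forms with elementary divisors $(1^{n-t},\varpi^t)$. Then $\CN(h,\phi)$ is the flat unitary Rapoport--Zink space of vertex type $t$, and $\phi'$ is $(-1)^{t(t-1)/2}$ times the indicator function of the corresponding double coset. Thus Theorem \ref{B} contains twisted arithmetic transfer identities for any two vertex types; identities for vertex lattices were anticipated in \cite[\S1.4]{Z24}. We do not treat ramified extensions or the global conjecture of \cite{Z24}.

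Section \ref{s2} constructs the cycles and Section \ref{s3} treats the analytic side. Section \ref{s4} proves local modularity, Section \ref{s5} unfolds the cycles, and Section \ref{s6} finishes the proof.

\subsection{Notations and Conventions}
\begin{itemize}
\item We write $O=O_F$, fix a uniformizer $\varpi$ of $F_0$ with $v(\varpi)=1$, and put $q=p^f$. The ring $\breve O=O_{\breve F}$ has residue field $\mathbb F$, and $\mathbf C$ is a completed algebraic closure of $\breve F$.
\item $\psi$ is an unramified additive character of $F_0$, extended to $K$ by the trace. Standard compact open subgroups have volume one. For $a\in X_k$, the measure $d_aw$ on $K^k$ is self-dual, and $\widehat\Phi(u)=\int\Phi(w)\psi(a(w,u))\,d_aw$. Locally integrable functions are transformed as distributions.
\item $K^k=\langle e_1,\dots,e_k\rangle\subset K^n$, and $e_{n+1}=0$. For a lattice $L$, put $L_k=L\cap K^k$ and $\gr_kL=L_k/L_{k-1}\subset K$.
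\item $N_k\subset N$ is the subgroup fixing $K^k$ pointwise, and $\psi_k(\nu)=\psi(\sum_{i>k}\nu_{i,i+1})$, extended trivially to $\GL_k(K)N_k$. For $w\in K^k$, the element $\bn(w)$ sends $e_{k+1}$ to $e_{k+1}+w$ and fixes the other $e_i$.
\item For $b\in X_k$ and $\beta_{k+1},\dots,\beta_n\in F_0^\times$, put $\tilde b=b\oplus\mathrm{diag}(\beta_{k+1},\dots,\beta_n)$.
\item $\CH'=\mathbb C[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n}$ by the Satake isomorphism, and likewise for $\CH$. The Schur polynomials $s_\lambda$ satisfy $\BC(s_\lambda)=s_\lambda(x^2)$.
\item Cycles are locally finite and have complex coefficients. Dimensions are absolute. The structure sheaf of a cycle is defined by linearity.
\end{itemize}

\section{Hermitian cycles on Rapoport--Zink spaces}\label{s2}

\subsection{The Rapoport--Zink space and its reduced locus}

Let $\BE$ be the principally polarized formal $O_{F_0}$-module over $\mathbb F$ with $O$-action of signature $(1,0)$, and let $\CE$ be its canonical lifting. The space $\CN$ classifies strict formal $O_{F_0}$-modules $X$ with $O$-action of signature $(n-1,1)$, framed by an $O$-linear quasi-isogeny $\rho$ to $\BE^n$. Let $\hgt$ be the $O_{F_0}$-height of $\rho$. The space $\CN$ is formally smooth of relative dimension $2n-2$ over $\breve O$, and the components of $\CN_\red$ are projective \cite{RZ}.

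For non-zero $u\in\BV=F^n$ and $\xi\in\BV^*$, let $\CZ(u)$ and $\CZ^*(\xi)$ be the loci where $u:\CE\to X$ and $\xi:X\to\CE$ are homomorphisms. They are Cartier divisors by Grothendieck--Messing theory \cite[\S2]{Z24}. The obstruction to lifting identifies their normal bundles with $\Lie_0$ and $\fl^{-1}$. Here $\Lie_0$ is the rank one eigenspace of $\Lie X$, and $\fl$ is the rank one eigenspace of the Hodge filtration.

Over a perfect ring, use covariant Dieudonn\'e modules and write
\[
\Hom_O(M(\BE),M(X))=\bigoplus_{i\in\mathbb Z/2f}M_i,
\]
with $\Lie_0$ in degree $0$. The Verschiebung $\mathsf V$ fixes $\BV$. We have $\mathsf VM_{i+1}=M_i$ for $i\neq0,f$, while $M_0/\mathsf VM_1\cong\Lie_0$ and $\mathsf VM_{f+1}/M_f\cong\fl$. Put $M^+=M_0$ and $M^-=\mathsf VM_1$, and let $\tau$ be the $q^2$-Frobenius. Then
\begin{equation}\label{chain}
\mathsf V^iM_i=M^-\quad(1\le i\le f),\qquad\mathsf V^iM_i=\tau^{-1}M^+\quad(f<i\le2f).
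\end{equation}
A geometric point is thus a pair of lattices such that $M^-$ and $\tau M^-$ have colength one in $M^+$.

Let $L^-\subset\BV$ be the largest $O$-lattice in $M^-$, and $L^+$ the smallest one whose span contains $M^+$. Then $\Hom_O(\BE,X)=L^-$ and $\Hom_O(X,\BE)=(L^+)^\perp$.

\begin{lemma}\label{strata}
We have $\varpi L^+\subset L^-$. Put $U=L^+/L^-$, let $S^\pm$ be the images of $M^\pm$ in the base change of $U$, and let $j=\dim S^+$. There is a vector $y$, unique up to scalars and lying in no rational hyperplane, with
\[
S^-=\langle y,\dots,\tau^{j-2}y\rangle,\qquad S^+=\langle y,\dots,\tau^{j-1}y\rangle.
\]
\end{lemma}
\begin{proof}
Extend the chain $M^-\subset M^+$ upwards by $M\mapsto M+\tau M$ and downwards by $M\mapsto M\cap\tau^{-1}M$, until reaching the spans of $L^\pm$. By induction, consecutive terms $M\subset M'$ have colength one and satisfy $\tau M\subset M'$. Hence $M'=M+\tau M$ unless $M$ is the bottom term. So the chain is generated by the Frobenius translates of a generator $y$ of the bottom step, and these are killed by $\varpi$.
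\end{proof}

Thus, up to perfection, $\CN_\red$ is stratified by Drinfeld half spaces of dimension $\dim U-1$. It has dimension $n-1$. Its components of this dimension are the closures $B_{L,j}$, $1\le j\le n$, of the strata with $L^-=L$ and $L^+=\varpi^{-1}L$; compare Helm--Tian--Xiao \cite{HTX}.

Attach to a point $x$ the measure $d_xu=q^{\hgt(x)}du$ on $\BV$. Since $\hgt(x)$ is the sum of the colengths of $M^\pm$ in the standard lattice,
\begin{equation}\label{volL}
\vol(L^+,d_xu)=q^{1+2(\dim U-j)}.
\end{equation}

\begin{lemma}\label{basic}
An irreducible branch in the special fiber of $\CN$ lies in $\CN_\red$ if $X$ is isoclinic at its generic point.
\end{lemma}
\begin{proof}
It suffices to treat maps from $\mathrm{Spf}\,\mathbb F[[t]]$. An isoclinic group over $\mathbb F[[t]]$ is isogenous to a constant one \cite[\S3]{OZ}. By rigidity, a multiple of $\rho$ is then an isogeny. So the map factors through a closed subscheme, hence through $\CN_\red$.
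\end{proof}

\subsection{Weighted cycles}\label{weighted}

A point $x\in\CN(O_{\mathbf C})$ has a period $(\fl,\fh)$. It consists of a line in $\BV\otimes_F\mathbf C$ and a hyperplane in the conjugate base change, with quotient $\Lie_0$. Put $T_x=\Hom_O(T\CE,TX)$ and $V_x=T_x[1/\varpi]$. The period map is \'etale, and the fiber through $x$ is the set of lattices in $V_x$ \cite[Ch.~5]{RZ}. A quasi-homomorphism of framing objects lifts up to isogeny if and only if it respects periods. It is then integral if and only if it is so on Tate modules.

If a hermitian form $h$ lifts up to isogeny, computing the height of $X\to X^\vee$ in two ways gives
\begin{equation}\label{height}
v(\det h|T_x)=v(\det h)+\hgt(x).
\end{equation}
Note that $\hgt(x)$ is odd.

Fix $1\le k\le n$ and a form $a\in X_k$ over $F$. Let $a^\dagger\in X_k$ have the opposite parity of $v(\det)$. Put
\[
P(a)=\U(a)\ltimes\Hom(F^n/F^k,F^k),\qquad D(a)=\{(\fl,\fh):\fl\subset F^k_{\mathbf C},\ \fh\cap F^k_{\mathbf C}=\fl^{\perp_a}\}.
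\]
The variety $D(a)$ is smooth of dimension $n-1$. Extend $a^{-1}$ by zero to a quasi-homomorphism $X^\vee\to X$. Then $x$ lies over $D(a)$ exactly when $a^{-1}$ and the $e_i^*$, $i>k$, lift up to isogeny; the alternative $\fh\supset F^k$ violates weak admissibility. By \eqref{height} in rank $k$, there is an isomorphism $V_x\cong F^n$ carrying these tensors to $(a^\dagger)^{-1}$ and $e_i^*$. It is unique up to $P(a^\dagger)$.

Write $dc$ for the standard measure on $F^{n-k}$, and measure $T_x$ by $d_{a^\dagger}w\,dc$. Then
\begin{equation}\label{meas}
d_aw\,dc=\vol(T_x)\,d_xu .
\end{equation}
Indeed, the ratio of the two sides is an isogeny invariant, hence a locally constant function of the period. The periods in $D(a)$ with the same $\fl$ as $x$ form an affine space of extensions, all admissible by \cite[Thm.~C]{SW}. At the split extension, \eqref{meas} is \eqref{height}.

\begin{definition}
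A \emph{weight} is a $P(a^\dagger)$-invariant function $\Theta$ on lattices, or on pairs of lattices, in $F^n$, supported on finitely many $\U(a^\dagger)N_k$-orbits. It gives multiplicities to the points of $\CN$, or to the isogenous pairs in $\CN\times\CN$, lying over $D(a)$. The $n$-dimensional cycle $\CW(a,\Theta)$ is the flat closure. For $k=n$ we put $\CN(h,\phi)=\CW(h,\phi(h^\dagger|\cdot))$.
\end{definition}

To see that the closure exists, take one $P(a^\dagger)$-orbit. For some $c$, its points lie in the closed formal subscheme where $\varpi^ca^{-1}$ and the $\varpi^ce_i^*$ lift. For pairs we also require $\varpi^c$ times the quasi-isogenies between the two factors to lift, which makes both projections projective. On an affine open $\mathrm{Spf}\,R$ of this locus, $R[1/\varpi]$ is regular. The isomorphism class of the Tate modules with their tensors is constant on each connected component of its spectrum, and we take the closures of the relevant components. The $N_k$-translates are locally finite, since $L^-$ bounds the covectors that lift. The locus where $h$ is a principal polarization is formally smooth, so it equals $\CN(h,\one)$.

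For either $K$, call a set of lattices \emph{$k$-bounded} (for $a$) if, for some $c$, its members satisfy
\[
\varpi^cL_k^{\vee_a}\subset L_k,\qquad\gr_iL\subset\varpi^{-c}O_K\ \ (i>k),\qquad q^{-c}\le\vol(L)\le q^c.
\]
The same term applies to subsets of $\CN$ through $L=L^-$. By construction and \eqref{meas}, $\CW(a,\Theta)$ is $k$-bounded. Call $(a,b)\in X_k^2$ \emph{separable} if $A=b^{-1}a$ has distinct eigenvalues, and put $G_A=\U(a)\cap\U(b)$.

\begin{lemma}\label{finite}
Consider a set of lattices that is $k$-bounded for $a$ and $n$-bounded for $\tilde b$. If $(a,b)$ is separable, it is finite modulo $G_A$. If $(a,b,w)$ is regular, only finitely many members contain $\varpi^c(e_{k+1}+w)$, and this holds locally uniformly in $(b,w)$.
\end{lemma}
\begin{proof}
The volumes of $L_k$ and of the $\gr_iL$, $i>k$, are bounded above, and their product is bounded below. So each is bounded on both sides. Hence, up to bounded index, $L=L_k\oplus O_K^{n-k}$ and $L_k$ is self-dual for both $a$ and $b$. The first claim follows because the orbit of a separable pair is closed. In the second case $L_k$ contains a fixed multiple of the basis $w,Aw,\dots,A^{k-1}w$.
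\end{proof}

Let $(a,b)$ be separable over $F$, and write $E=F_0[A]=\prod E_i$ and $F^k=\bigoplus V_i$. Choose linear forms $E_i\to F_0$ for which $O_{E_i}$ is self-dual. Through them, $a$ comes from $E_i\otimes F$-hermitian forms $\langle\,,\rangle$ on the lines $V_i$. Call $i$ \emph{inert} if $E_i\otimes F$ is a field. In that case let $V_i^\dagger$ be the other hermitian line, and put $V^{(i)}=V_i^\dagger\oplus\bigoplus_{l\ne i}V_l$.

\begin{lemma}\label{supports}
Let $\CW=\CW(a,\Theta)$. For pairs, cycles are pulled back from either factor.
\begin{enumerate}
\item Let $\CZ$ be $\CZ(e_{k+1}+w)$ with $w\in F^k$, or $\CZ^*(\xi)$ with $\xi|_{F^k}\ne0$. The vertical components of $\CW\cdot\CZ$ lie in the reduced locus. If $k=1$, so does the whole special fiber of $\CW$.
\item Let $(a,b)$ be separable. The special fiber of $\CW\cap\CN(\tilde b,\phi)$ is supported in the reduced locus. The generic fibers meet transversally. They meet over $[E_i:F_0]$ periods for each inert $i$, and there $V_x=V^{(i)}\oplus F^{n-k}$.
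\end{enumerate}
\end{lemma}
\begin{proof}
(1) A branch of such a component is a branch of the special fiber of $\CW$. It is therefore stable under a finite index subgroup of a compact open subgroup of $P(a)$. This subgroup is Zariski dense, and all translates of the vector or covector under it lift along the branch. In the first case they span a space containing $F^k$. In the second case, together with the $e_i^*$ for $i>k$, they span $\BV^*$. Since $X$ already has the quotient $\BE^{n-k}$ up to isogeny, it is isoclinic. For $k=1$ this quotient alone forces $X$ to be isoclinic. Apply Lemma \ref{basic}.

(2) On the intersection, $X$ is isogenous to the product of $\CE^{n-k}$ and groups with complex multiplication by fields. In characteristic $p$ each factor is isoclinic, with the same slope as at a closed point. So Lemma \ref{basic} applies.

The intersection $D(a)\cap D(\tilde b)$ is the reduced scheme of eigenlines of $A$. An eigenline in a non-inert factor lies in a rational isotropic subspace, which is contained in $\fh$, so it is not weakly admissible. An eigenline in an inert factor is the period of a CM group times a power of $\CE$. By \eqref{height}, the hermitian line of the CM factor is $V_i^\dagger$.
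\end{proof}

\subsection{Intersection numbers}

\begin{lemma}\label{IT}
Let $\CA=\CN(h,\phi)$. Let $\CF$ be a coherent sheaf of dimension $\le d$ on $\CN$ or $\CN\times\CN$. Suppose that its support meets the pullback of $\CA$ in a locally finite union $\CI$ of projective $\breve O$-schemes.
\begin{enumerate}
\item Modulo classes of smaller dimension, $\CF\otimes^{\mathbb L}\CO_\CA$ is represented by a $(d-n+1)$-cycle on $\CI$ depending only on the $d$-cycle of $\CF$. It may be chosen invariant under a torsion-free discrete subgroup of $\GL(\BV)$ preserving both cycles.
\item Let $d=n-1$. If the intersections with $g\CA$ stay in a quasi-compact set for $g$ near $1$, then $\chi(\CF\otimes^{\mathbb L}\CO_{g\CA})$ is constant for $g$ near $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By linearity, assume $\CA$ is a flat closed formal subscheme. The product is then the derived restriction of $\CF\boxtimes_{\breve O}\CO_\CA$ to a graph, regularly embedded of codimension $2n-2$ with ideal $I$. Deformation to the normal cone \cite{Fu} replaces this sheaf by its $I$-adic associated graded. That is a sheaf of dimension $\le d+n-1$ on a vector bundle of rank $2n-2$ over $\CI$. Its top cycle is computed by lengths in local rings and depends only on the top cycle of $\CF$. By homotopy invariance, restriction to the zero section lowers the dimension filtration by $2n-2$. Choose a representative for each component of the cone. A group as in (1) permutes these components freely, so the choice can be made equivariantly.

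In (2), $I$ contains an ideal of definition on the support, because $\CI$ is a scheme. An element $g$ near $1$ acts trivially on any given infinitesimal neighborhood of the quasi-compact set. It therefore changes the generators of $I$ only modulo $I^2$, and the graded sheaf is unchanged. (Compare Mihatsch \cite{Mi}.)
\end{proof}

\section{Orbital integrals, unfolding and fundamental lemmas}\label{s3}

\subsection{Fourier transforms of derivatives}

Let $(a,b)$ be separable over $F$. The regular orbits with the same $\mathrm{charpol}(A)$ are parametrized by $t=\langle w,w\rangle\in E^\times$. A function $\Omega$ on $E^\times$ thus gives functions on $F^k$ and on every $V^{(i)}$. Let $q_i$ and $r_i$ be the residue cardinality of $E_i$ and its ramification index over $F_0$. For inert $i$, $w_i\in V_i$ and $y\in V_i^\dagger$, put
\[
\kappa_i(w_i,y)=\frac{\max(|\langle w_i,w_i\rangle|_{E_i},|\langle y,y\rangle|_{E_i})^{-1}}{r_i(1-q_i^{-2})}.
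\]
Writing $w=(w_i,w^i)$ and using self-dual measures, define
\[
\CG\Omega(w)=\sum_{i\text{ inert}}[E_i:F_0]\int_{V_i^\dagger}\kappa_i(w_i,y)\,\Omega(y,w^i)\,dy.
\]

\begin{proposition}\label{Fourier}
For $\Phi\in C_c^\infty(E\times E)$, put
\[
\Omega(t,s)=\int_{E^\times}\Phi(x,t/x)\,\eta(\mathrm{Nm}\,x)\,|t/x^2|_E^{s/2}\,\frac{dx}{|x|_E},
\]
and define $\Omega^*$ in the same way from $\widehat\Phi$. As distributions on $F^k$,
\[
\Omega^*\equiv\eta(\det a)\,\big(\Omega+s\log q\cdot\CG\Omega\big)^{\wedge}\pmod{s^2}.
\]
\end{proposition}
\begin{proof}
By the Leibniz rule we may assume that $E$ is a field. Write $\eta_E=\eta\circ\mathrm{Nm}$, and use the unramified character of $E$ induced by $\psi$. Inserting the definition of $\widehat\Phi$ gives
\[
\Omega^*(t,s)=\int_EJ(tt',s)\eta_E(t')\Omega(t',s)\,dt',\qquad J(t,s)=\int\psi(x+t/x)\eta_E(x)|t/x^2|^{s/2}\frac{dx}{|x|}.
\]
Here $J$ is summed over the shells $v_E(x)=\text{const}$. For $s\in i\mathbb R$ the partial sums have logarithmic growth, which justifies the interchange and the differentiation in $s$.

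We have $J(t,-s)=\eta_E(t)J(t,s)$. So if $\eta_E(t)=1$, then $J(t,s)\equiv J(t,0)$. The latter is the kernel of the hermitian Fourier transform on invariant functions. This is immediate in the non-inert case. In the inert case it is the classical identity
\[
J(\zeta\bar\zeta,0)=(1+q_E^{-1})\int_{\theta\bar\theta=1}\psi(\zeta\theta)\,d\theta,
\]
see \cite[\S4]{WZ14}. Hence the $t'$ with $\eta_E(tt')=1$ contribute $\eta(\det a)\widehat\Omega$.

Now let $E$ be inert and $m=v_E(t)$ odd. A shell contributes zero if $v_E(x)\le-2$ or $v_E(t/x)\le-2$. So $J=0$ for $m<-1$, and for $m\ge-1$,
\[
J(t,s)=(1-q_E^{-1})\sum_{l=0}^m(-1)^lq_E^{s(l-m/2)}+q_E^{-1}\big(q_E^{-s(m+2)/2}-q_E^{s(m+2)/2}\big).
\]
Its derivative at $0$ is $-(1+q_E^{-1})\big(\frac{m+1}2+\frac1{q_E+1}\big)\log q_E$.

Let $\mathsf b_l$ be the indicator function of $v_E\langle w,w\rangle\ge l$, for $l$ of the parity that occurs. Then $\widehat{\mathsf b}_l=q_E^{-l}\mathsf b_{-l}$. If $v_E\langle y,y\rangle=m'$, then
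\[
r\kappa(\cdot,y)=\sum_{l\le m'-1}q_E^l\,\mathsf b_l+\frac{q_E^{m'+1}}{q_E+1}\,\mathsf b_{m'+1}.
\]
Put $m=v_E\langle u,u\rangle+m'$. The Fourier transform of this function at $u$ is $\frac{m+1}2+\frac1{q_E+1}$ for $m\ge-1$, and $0$ otherwise. Finally, $dy$ pushes forward to $(1+q_E^{-1})dt'$, and $[E:F_0]\log q=r\log q_E$. So the remaining $t'$ contribute the second term.
\end{proof}

\subsection{Unfolding on the analytic side}

Fix $\phi_0,\phi_1$ of degrees $m_0,m_1$, over either $K$, and $\alpha,\beta\in(F_0^\times)^n$. For $a\in X_k$ and lattices $\Lambda\subset K^n$, define recursively
\begin{gather*}
\Psi_n(a,w;\Lambda)=\phi_0(a|\Lambda)1_\Lambda(w),\qquad\Psi_k^*(a,\cdot\,;\Lambda)=\Psi_k(a,\cdot\,;\Lambda)^\wedge,\\
\Psi_{k-1}(a^\flat,w;\Lambda)=\Psi_k^*(a^\flat\oplus\alpha_k,\ e_k/\alpha_k;\ \bn(w)^{-1}\Lambda).
\end{gather*}
For $k<n$, the function $\Psi_k(a,0;\cdot)$ transforms by $\psi_k$ under $\U(a)N_{k+1}$ and is supported on finitely many orbits. This follows by induction, because the vectors of a given non-zero norm in a compact set form finitely many orbits under an open subgroup of the unitary group. As $\U(a)N_{k+1}$ fixes $e_{k+1}$, the function $\Psi_k$ is Schwartz in $w$. Put
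\[
\epsilon_k=(-1)^{m_0}\eta(\alpha_{k+1}\cdots\alpha_n),\qquad\sigma_n=(-1)^{(n-1)m_1},\qquad\sigma_{k-1}=\sigma_k\epsilon_k\eta(\alpha_k\beta_k^{k-1}).
\]
For $K=F$, we have $\Psi_k(a,\cdot\,;\cdot)=0$ unless $\eta(\det a)=\epsilon_k$.

Mark the split case by a prime. For regular $(a,b,w)$ of rank $k$, put
\[
O_k=\sum_\Lambda\Psi_k(a,w;\Lambda)\phi_1(\tilde b|\Lambda),\qquad O'_k=\sigma_k\sum_\Lambda\Psi'_k(a,w;\Lambda)\phi'_1(\tilde b|\Lambda)\chi_s\Big(\frac{\Delta(w)}{\det\Lambda}\Big).
\]
Define $O_k^*$ and $O_k'^*$ by using $\Psi^*$, and $\sigma_k\epsilon_k$ in place of $\sigma_k$. By Lemma \ref{finite} these sums are finite and locally constant. Through matching we view all of them as functions of hermitian triples. Note that $O_n'=\Orb$.

\begin{proposition}\label{unfold}
\begin{enumerate}
\item For separable $(a,b)$ we have $O_k^*=\widehat O_k$ and
\[
O_k'^*\equiv\epsilon_k\eta(\det a)\,(O_k'+s\log q\cdot\CG O_k')^\wedge\pmod{s^2}.
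\]
\item If $(a,b,u)=\big(a^\flat\oplus\alpha_k,\ \bn(w)^*(b^\flat\oplus\beta_k)\bn(w),\ e_k/\alpha_k\big)$, then $O_k^*(a,b,u)=O_{k-1}(a^\flat,b^\flat,w)$, and likewise for $O'$.
\item With sums over partitions, and $c(\alpha)=q^{-m_0}\prod_{k<n}|\alpha_1\cdots\alpha_k|$,
\begin{align*}
O_0&=c(\alpha)\sum_\lambda\Kl(s_\lambda*\phi_0;\alpha)\Kl(s_\lambda*\phi_1;\beta),\\
O_0'&=c(\alpha)\epsilon_0\omega(\alpha)\omega(\beta)\sum_{\lambda,\mu}(-1)^{|\lambda|}q^{s(|\mu|-|\lambda|)/2}\,\Kl(s_\lambda s_\mu*\phi_0';\alpha)\Kl(s_\lambda s_\mu*\phi_1';\beta).
\end{align*}
\end{enumerate}
Consequently, the identity $O_k=O_k'|_{s=0}$, for all $\alpha,\beta$ and all orbits, holds for every $k$ if it holds for one.
\end{proposition}
\begin{proof}
(1) By Lemma \ref{finite}, finitely many $G_A$-orbits of lattices contribute. In the split case $G_A=E^\times$. Each orbit gives an integral as in Proposition \ref{Fourier}, times a constant and a power of $q^{s/2}$.

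(2) We have $b^{-1}=(b^\flat)^{-1}+\beta_k^{-1}(e_k-w)(e_k-w)^*$. Hence $\Delta(u)=\pm\alpha_k^{-1}\beta_k^{1-k}\Delta(w)$. Now replace $\Lambda$ by $\bn(w)^{-1}\Lambda$.

(3) Unwinding the recursion gives
\[
\Psi_0(\Lambda)=c(\alpha)\,1[\gr_n\Lambda\subset O_K]\int_N\phi_0(\alpha|\nu^{-1}\Lambda)\psi_0(\nu)\,d\nu.
\]
Shintani's argument \cite{Sh} with the Pieri rule shows that every spherical Whittaker function $W$ is supported on dominant $\lambda$, where
\begin{equation}\label{shin}
W(\varpi^\lambda)=\delta(\lambda)^{1/2}(s_\lambda*W)(1),\qquad\delta(\lambda)=\vol(\varpi^\lambda N(O_K)\varpi^{-\lambda}).
\end{equation}
If $W$ has finite support modulo $N$, the Iwasawa decomposition then gives
\begin{equation}\label{whit}
\sum_\Lambda W(\Lambda)\phi(\beta|\Lambda)=\sum_\lambda\delta(\lambda)^{-1/2}W(\varpi^\lambda)\,\Kl(s_\lambda*\phi;\beta).
\end{equation}
Apply both formulas, noting that $\Kl$ does not change when $\psi_0$ is inverted. On the support of the sum, $(-1)^{m_1}\eta(\det\beta)=\epsilon_0$, so $\sigma_0=\epsilon_0\omega(\alpha)\omega(\beta)$.

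For the last claim, separable pairs are dense. Moreover every regular triple with $a(u,u)\,a(Au,u)\neq0$ is equivalent to one as in (2), compatibly with matching.
\end{proof}

\subsection{Spherical transfer and fundamental lemmas}

For odd $p$, the next theorem is due to Jacquet \cite{J05} and Offen \cite[Thm.~10.1]{Of}. We include a proof for all $p$. Its last step, by the Fourier transform, is in essence the argument of Mao--Wan \cite{MW}.

\begin{theorem}\label{JO}
There is a unique bijection $\CM\to\CM'$, $\phi\mapsto\phi'$, with $\Kl(\phi;\cdot)=\omega\,\Kl(\phi';\cdot)$. It preserves degrees, $\one'=\one$, and $(\varphi*\phi)'=\BC(\varphi)*\phi'$. The map $\Kl$ is injective on $\CM$ and on $\CM'$.
\end{theorem}
\begin{proof}
For increasing $\lambda\in\mathbb Z^n$, let $1_\lambda$ be the indicator function of the orbit of $\varpi^\lambda$. These functions form a basis. For increasing $\mu$, the principal minors show that $\Kl(1_\lambda;\varpi^\mu)=0$ unless $\lambda$ dominates $\mu$. For $\mu=\lambda$ the integrand is supported on $N(O_K)$ and the value is $1$. This gives injectivity and uniqueness.

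For unit functions, $O_n=O_n'|_{s=0}$ is the Jacquet--Rallis fundamental lemma for Lie algebras, proved for all $p$ in \cite{BP}. Proposition \ref{unfold} and the Cauchy identity
\begin{equation}\label{cauchy}
\sum_{\lambda,\mu}(-1)^{|\lambda|}s_\lambda s_\mu\otimes s_\lambda s_\mu=\sum_\lambda\BC(s_\lambda)\otimes\BC(s_\lambda)
\end{equation}
give $\sum P_\lambda(\alpha)P_\lambda(\beta)=\sum P'_\lambda(\alpha)P'_\lambda(\beta)$. Here $P_\lambda=\Kl(s_\lambda*\one;\cdot)$ and $P'_\lambda=\omega\,\Kl(\BC(s_\lambda)*\one;\cdot)$. In each degree, the matrices $P_\lambda(\varpi^{-2\mu})$ and $P'_\lambda(\varpi^{-2\mu})$ are triangular with positive diagonal. They are equal by uniqueness of the Cholesky factorization. Taking $\alpha=\varpi^{-2\mu}$ and any $\beta$ gives $P_\lambda=P'_\lambda$. So $\varphi*\one$ matches $\BC(\varphi)*\one$.

For either $K$, consider the operators
\[
\mathsf F_d\phi(h)=|\det h|^{-n}\int_{v(\det yh^{-1})=d}\phi(y)\psi(\tr\,yh^{-1})\,dy,
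\]
with the additive measure on hermitian matrices and $\psi$ evaluated on $F_0$. They commute with $\GL_n(K)$. Jacquet \cite{J03} proved that matching Schwartz functions have matching Fourier transforms, up to a constant, for the pairing $\tr(xw_nyw_n)$ with $w_n$ the long Weyl element. Compose with $h\mapsto w_nh^{-1}w_n$. It follows that $\mathsf F_d$ preserves matching, up to a factor depending only on $d$ and the parity of the degree. The same holds for $h\mapsto\varpi^{\pm1}h$.

By the Godement--Jacquet functional equation \cite{GJ}, $\sum_d\mathsf F_dT^d$ acts on $\CM'$ by a non-zero multiple of
\[
\prod_i\frac{1-c_1(x_iT)^{-1}}{1-c_2x_iT},\qquad c_1c_2=q^{-1}.
\]
Taking logarithms shows that its coefficients and $(x_1\cdots x_n)^{\pm1}$ generate $\CH'$. Hence for every $\phi'$ there is $\phi$ such that $\varphi*\phi$ matches $\BC(\varphi)*\phi'$ for all $\varphi$. The map $\phi'\mapsto\phi$ is triangular with diagonal entries $\pm1$, so it is bijective.
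\end{proof}

From now on $\phi_i'$ is the transfer of $\phi_i$.

\begin{corollary}[Fundamental lemma]\label{FL}
We have $O_k=O_k'|_{s=0}$ for all $\phi_0,\phi_1$ and $0\le k\le n$.
\end{corollary}
\begin{proof}
For $k=0$, use \eqref{cauchy} and Theorem \ref{JO}. Then apply Proposition \ref{unfold}.
\end{proof}

Write $\phi'=z_\phi*\one$ with $z_\phi\in\CH'$, and put $R\phi(\beta)=\int_N\phi(\nu^*\beta\nu)\,d\nu$. For constants $c_i\ne0$, identify $R\phi$ with the series $\sum_\mu R\phi(\varpi^\mu)c^\mu x^{-\mu}$. It lies in the domain $\CR$ obtained from $\mathbb C[[x_2/x_1,\dots,x_n/x_{n-1}]]$ by adjoining all $x_i^{\pm1}$. Up to a constant, $x_i$ acts by $\beta_i\mapsto\varpi\beta_i$.

\begin{lemma}\label{R}
For suitable $c_i$ we have $R\phi=z_\phi\cdot R\one$ for all $\phi\in\CM$.
\end{lemma}
\begin{proof}
Fix $\beta$. For sufficiently regular dominant $\lambda$, \eqref{shin} gives
\[
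R\phi(\beta)=\delta(\lambda)^{-1/2}\,\Kl(s_\lambda*\phi;\varpi^{-2\lambda}\beta).
\]
Let $\varrho=(n-1,\dots,0)$, so that $s_\varrho=\prod_{i<j}(x_i+x_j)$ and $\BC(s_\lambda)s_\varrho=s_{2\lambda+\varrho}$. Suppose $z_\phi=s_\varrho z$. Apply Theorem \ref{JO}, and then \eqref{shin} in one factor. We get
\[
R\phi(\beta)=\text{const}\cdot\omega(\beta)\iint_{N(F_0)^2}(z*\one)({}^t\nu_2\,\varpi^\varrho\beta\,\nu_1)\,\psi_0(\nu_2)\,d\nu_1\,d\nu_2.
\]
By the definition of the Satake transform, for suitable $c_i$ this series is $z$ times a fixed series. Now take $\varphi\in\CH$ with $\BC(\varphi)=\prod_{i<j}(x_i^2-x_j^2)^2$, a multiple of $s_\varrho$. Then $R(\varphi*\phi)=z_\phi R(\varphi*\one)$ for every $\phi$. Again by the Satake transform, $R(\varphi*\phi)$ is $R\phi$ times a fixed non-zero Laurent polynomial, which we cancel.
\end{proof}

\section{Local modularity of mirabolic special cycles}\label{s4}

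\subsection{The statement}

For a smooth proper connected curve $C\to\CN_\red$, let $I(u)$ and $I^*(\xi)$ be the degrees of $\CO(\CZ(u))$ and $\CO(\CZ^*(\xi))$ on $C$. For $x\in\CN(O_{\mathbf C})$, let them be the valuations at $x$ of local equations of these divisors. In the second case they have bounded support. They also have at most logarithmic singularities along proper subspaces, since a homomorphism respects Hodge filtrations. In both cases put
\[
G(u)=I(u)+\int_{\BV^*}I^*(\xi)\,\psi(-\xi(u))\,d\xi,
\]
where $d\xi$ is dual to $d_xu$.

\begin{theorem}[Local modularity]\label{mod}
\begin{enumerate}
\item For a curve, $I$ and $I^*$ are Schwartz functions and $G=0$.
\item Let $x$ have a period as in Lemma \ref{supports}(2). Write $\BV=V_i\oplus V'$ and $V_x=V_i^\dagger\oplus V'$. For $u=(u_i,u')$ with $u_i\ne0$,
\[
G(u)=\int_{V_i^\dagger}\kappa_i(u_i,y)\,1_{T_x}(y,u')\,dy .
\]
\end{enumerate}
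\end{theorem}

\subsection{Vertical curves}

\begin{proof}[Proof of Theorem \ref{mod}(1)]
Work on the perfection of $C$, and put $Q=q^2$. Apply Lemma \ref{strata} at the generic point, and put $d=\dim U$. Then $S^\pm$ are subbundles of $U\otimes\CO_C$, and $y$ is a rational section. The function $I$ vanishes outside $L^+$, and $I^*$ vanishes outside $(L^-)^\perp$. The normal bundles and \eqref{chain} give
\[
I=\deg(S^+/S^-)\ \text{ on }L^-,\qquad qI^*=-\deg(S^+/\tau S^-)\ \text{ on }(L^+)^\perp.
\]

For the other values we compute multiplicities at a closed point $c$. Let $R$ be its perfect valuation ring and $t\in R$ a non-zero non-unit. The Dieudonn\'e functor over $R/t$ is fully faithful \cite[Thm.~A]{SW}. The ring $A_{\mathrm{cris}}(R/t)$ is torsion-free, and modulo $p$ it is free over $R/t^p$. So $u\in L^+$ is a homomorphism over $R/t$ if and only if $t^p$ divides its class in every $\varpi^{-1}M_i/M_i$.

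The valuation of that class is $p^i$ times the valuation of $u$ modulo $\mathsf V^iM_i$. By \eqref{chain}, it is smallest for $i=1$. For $\xi$ the same argument applies, with the minimum at $i=f+1$. The multiplicities of $\CZ(u)$ and $\CZ^*(\xi)$ at $c$ are therefore
\[
v_c(u\bmod S^-)\qquad\text{and}\qquad q^{-1}v_c(\xi|_{S^+}).
\]
In particular $I$ and $I^*$ are functions on $U$ and $U^*$.

Filter $U^*$ by $\nu(\xi)=v_c(\xi(y))$. Choose an adapted basis $\xi_1,\dots,\xi_d$, with values $\nu_1\le\dots\le\nu_d$. Put $\nu_0=0$ and $U_l=\langle\xi_{l+1},\dots,\xi_d\rangle^\perp$. The Pl\"ucker coordinates of $y\wedge\dots\wedge\tau^{r-1}y$ are Moore determinants. The one attached to an $r$-dimensional subspace of $U^*$ is the product of $\xi(y)$ over representatives of its lines. If the subspace has jumps $\nu'_1\le\dots\le\nu_r'$, its valuation is $\sum_lQ^{r-l}\nu_l'$. Minimize over all subspaces, over those inside $u^\perp$, and over those containing $\xi$. For $u,\xi\neq0$ this gives
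\begin{gather*}
v_c(y\wedge\dots\wedge\tau^{r-1}y)=\sum_{l=1}^rQ^{r-l}\nu_l,\qquad v_c(\xi|_{S^+})=\nu(\xi)-\min(\nu(\xi),\nu_j),\\
v_c(u\bmod S^-)=\sum_{l=1}^{j-1}Q^{j-1-l}(\nu_{l+1}-\nu_l)1_{U_l}(u).
\end{gather*}
The first formula computes $\deg S^\pm$. Sum over $c$ and use $\sum_c\nu(\xi)=0$. On all of $U$ and $U^*$ we obtain
\[
I=\sum_c\sum_{l=0}^{j-1}(\nu_{l+1}-\nu_l)\,Q^{j-1-l}\,1_{U_l},\qquad I^*=-\sum_c\sum_{l=0}^{j-1}(\nu_{l+1}-\nu_l)\,q^{-1}1_{U_l^\perp}.
\]
By \eqref{volL}, each point of $U^*$ has mass $q^{-1}Q^{j-d}$. So the Fourier transform of $q^{-1}1_{U_l^\perp}$ is $Q^{j-1-l}1_{U_l}$, and $G=0$.
\end{proof}

\subsection{Horizontal curves}

\begin{proof}[Proof of Theorem \ref{mod}(2)]
\emph{Step 1: a family of extensions.} By \cite[Thm.~B]{SW}, $p$-divisible groups over $O_{\mathbf C}$ are classified by their Tate modules with Hodge--Tate filtration. The pair $(TX,\Lie_0)$ therefore defines a one-dimensional group. Its generic fiber is $H=\log^{-1}(\Lie_0)\subset X_{\mathbf C}$, a disjoint union of open unit discs. For $P\ne0$ in the identity component $H^0$, let $v(P)$ be the valuation of a coordinate. Put $v(P)=0$ off $H^0$.

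Fix a generator of $T\CE$. It embeds $V_x$ and $\BV$ into the universal cover $\widetilde H$. Let $P_u\in H$ be the image of $u\in\BV$. After rescaling $\log$, we have $\log P_u=u\bmod\fh$.

Consider the Rapoport--Zink space for $\BV\oplus Fe$. For $P\in H$ with lift $\tilde P\in\widetilde H$, let $x_P$ be its point with period and lattice
\[
\big(\fl,\ \fh+\mathbf C(e-\log P)\big),\qquad T_x+O\,(e-\tilde P).
\]
By the description of Rapoport--Zink spaces through universal covers \cite[Thm.~D and \S6.5]{SW}, the map $P\mapsto x_P$ is analytic. The divisor $\CZ(e)$ pulls back to the reduced point $0$. The divisor $\CZ^*(\xi)$ pulls back to the empty set if $\xi(\fl)\neq0$, which holds for almost all $\xi$.

Let $g(P)$ be the value at $e$ of the function $G$ of $x_P$. The point $x_{P_u}$ is the translate of $X\times\CE$ by $e\mapsto e-u$. Hence $g(P_u)=G(u)$.

\emph{Step 2: $G(u)=v(P_u)$.} Let $P,P'\ne0$ lie in one component of $H$, with coordinate $Y$. Choose a closed subdisc containing $P,P'$ in one residue class, together with $0$ if the component is $H^0$. Take a semistable model of this disc mapping to the Rapoport--Zink space. The function $\theta=(Y-Y(P))/(Y-Y(P'))$ reduces to $1$ on the non-proper component. So
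\[
\mathrm{div}\,\theta=[P]-[P']+\sum m_lC_l
\]
with proper curves $C_l$. Intersection of divisors on the model is commutative \cite{Gu}. Thus the degree of a special divisor on $\mathrm{div}\,\theta$ is the sum of $v(\theta)$ over its generic fiber. This is $v(P)-v(P')$ for $\CZ(e)$, and $0$ for almost all $\CZ^*(\xi)$. By part (1), the curves $C_l$ contribute nothing to $G$. Therefore
\[
g(P)-g(P')=v(P)-v(P').
\]

Now $\widetilde H=\widetilde H_i\times V'$, where $H_i$ comes from the CM factor and is a Lubin--Tate group for $E_i\otimes F$. So the component of $P_u$ does not depend on $u_i$. As $u_i\to\infty$, $v(P_u)\to0$, and $G(u)\to0$ by the Riemann--Lebesgue lemma. Hence $G(u)=v(P_u)$.

\emph{Step 3: the valuation.} Rescale the forms by an element of $E_i^\times$ so that $V_i^\dagger$ has a self-dual lattice $T_i$. This does not change $\kappa_i\,dy$. For $y\in\widetilde H_i$, put
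\[
\mathrm{val}(y)=\lim_{m\to\infty}v(y\bmod\varpi^mT_i)/\vol(\varpi^mT_i).
\]
An isogeny of one-dimensional formal groups sends $P$ to a point of valuation $\sum v(P-P')$, with $P'$ running over the kernel. It follows that
\[
v(P_u)=\int_{V_i^\dagger}\mathrm{val}(u_i-y)\,1_{T_x}(y,u')\,dy.
\]
The function $\mathrm{val}$ is ultrametric and homogeneous under $(E_i\otimes F)^\times$. By the known valuations of Lubin--Tate torsion points, for $y\in V_i^\dagger$ and $u_i\in V_i$,
\[
\mathrm{val}(y)=\frac{|\langle y,y\rangle|^{-1}}{r_i(1-q_i^{-2})},\qquad\mathrm{val}(u_i)=\vartheta\,\frac{|\langle u_i,u_i\rangle|^{-1}}{r_i(1-q_i^{-2})},
\]
with some constant $\vartheta>0$.

To find $\vartheta$, take $V'=0$ and $T_x=T_i$. Then $X$ is principally polarized, so $G=I+\widehat I$ equals its Fourier transform. On the other hand $G(u)=v(P_u)$, so $G=\sum_{l\text{ odd}}c_l\mathsf b_l$, with $c_l=1/r_i$ for $l\gg0$ and $c_l=\vartheta q_i^l/r_i$ for $l\ll0$. Since $\widehat{\mathsf b}_l=q_i^{-l}\mathsf b_{-l}$, we get $\vartheta=1$.

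The norms on $V_i$ and $V_i^\dagger$ have opposite parity, so $\mathrm{val}(u_i)\ne\mathrm{val}(y)$. Hence $\mathrm{val}(u_i-y)$ is their minimum, which is $\kappa_i(u_i,y)$.
\end{proof}

\section{Unfolding on the geometric side}\label{s5}

\subsection{Cycles of level $k$}

Fix $\phi_0$, numbers $\alpha_{k+1},\dots,\alpha_n$, and $a\in X_k$ with $\eta(\det a)=-\epsilon_k$. Write $e=e_{k+1}$.

\begin{definition}\label{level}
For $0\le k<n$, a \emph{cycle of level $k$} is an $(n-1)$-cycle $\CY$ on $\CN$ with the following properties.
\begin{enumerate}
\item $g\CY=\psi_k(g)^{-1}\CY$ for $g\in\U(a)N_{k+1}$.
\item Its support is $k$-bounded, and $\varpi^ce\in L^-$ on it for some $c$.
\item Its generic fiber lies over $D(a)\cap\{e\in\fh\}$ and has multiplicity $\Psi_k(a^\dagger,0;T_x)$, the isomorphism $V_x\cong F^n$ being chosen to fix $e$. For $k=0$ the generic fiber is empty.
\item Its vertical components are among the $B_{L,j}$.
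\end{enumerate}
We put $\CY(w)=\bn(w)\CY$. The cycle of level $n$ is the family $\CY(w)=\CN(a,\phi_0)\cdot\CZ(w)$.
\end{definition}

Let $(a,b,w)$ be regular. The intersection of $\CY(w)$ with $\CN(\tilde b,\phi_1)$ is quasi-compact by Lemma \ref{finite}. We claim that it is a projective scheme. For the components $B_{L,j}$ this is clear. For the others, multiples of $a^{-1}$, $\tilde b^{\pm1}$, $e+w$ and the $e_i^*$ ($i>k$) lift on the intersection. Hence so do multiples of the $e_i$ ($i>k$) and of the $A^{-l}w$ ($l<k$), which form a basis of $\BV$. At fixed height, the locus where a basis lifts is projective over $\breve O$ with empty generic fiber. This proves the claim, and shows in particular that $\Int$ is defined. By Lemma \ref{IT},
\[
\Diff(\CY,\phi_1)=\partial O_k'(a,b,w)+\big(\CY(w)\cdot\CN(\tilde b,\phi_1)\big)\log q
\]
is a locally constant function of $(b,w)$, depending also on $\beta_{k+1},\dots,\beta_n$. Theorem \ref{B} says that it vanishes for $k=n$.

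\subsection{Lowering the level}

\begin{proposition}\label{step}
Let $\CY$ have level $k\ge1$. There are cycles $\CY^*(u)$, for non-isotropic $u\in F^k$, independent of $\phi_1$ and $\tilde b$, with the following properties.
\begin{enumerate}
\item In a basis where $(a,u)=(a^\flat\oplus\alpha_k,e_k/\alpha_k)$, the cycle $\CY^*(u)$ has level $k-1$.
\item Let $(a,b)$ be separable and $\CA=\CN(\tilde b,\phi_1)$. Then $\CY^*(u)\cdot\CA$ is locally constant in regular $u$, and
\[
\CY^*(\cdot)\cdot\CA+\big(\CY(\cdot)\cdot\CA\big)^\wedge=(\CG O_k)^\wedge .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Construction.} Let $k<n$ and let $m$ be large. When $\Psi_k(a^\dagger,w;\Lambda)\ne0$, put
\[
\Theta\big(\Lambda,\ \varpi^m\Lambda+O(e+w)\big)=\Psi_k(a^\dagger,w;\Lambda),
\]
and put $\Theta=0$ on all other pairs. For $k=n$, put $\Theta(\Lambda,\Lambda)=\phi_0(a^\dagger|\Lambda)$ and $\Theta=0$ off the diagonal. The function $\Psi_k$ is Schwartz in $w$ and involves finitely many $\U(a^\dagger)N_k$-orbits of $\Lambda$. So $\Theta$ is a well-defined weight. It transforms by $\psi_k$, and
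\begin{equation}\label{theta}
\Psi_k(a^\dagger,w;\Lambda)=\sum_{\Lambda'}\Theta(\Lambda,\Lambda')\,1_{\Lambda'}(e+w).
\end{equation}

Let $\CW=\CW(a,\Theta)$, with projections $p_1,p_2$, and let $T'$ be the Tate lattice of the second factor. By \eqref{meas}, $\vol(T')$ depends only on the height. For $c\in F^{n-k}$, let $\xi_{u,c}=(a(\cdot,u),c)\in\BV^*$. Put
\begin{align*}
\CY_1(w)&=p_{1*}\big(\CW\cdot p_2^*\CZ(e+w)\big),\\
\CY_1^*(u)&=\int_{F^{n-k}}p_{1*}\big(\vol(T')\,\CW\cdot p_2^*\CZ^*(\xi_{u,c})\big)\,\psi(-\xi_{u,c}(e))\,dc.
\end{align*}
Locally on $\CN$ the integrand has compact support. It is locally constant in $c$, because multiples of the $e_i^*$, $i>k$, lift on $\CW$.

The conditions on periods cut $D(a)$ transversally. So by \eqref{theta}, $\CY_1(w)$ and $\CY(w)$ have the same generic fiber. By Lemma \ref{supports}(1),
\[
\CV(w):=\CY(w)-\CY_1(w)=\sum_Bm_B(w)\,B,
\]
with $B$ running over the $B_{L,j}$. For $k=n$ this difference is zero. Otherwise $\CV(w)=\bn(w)\CV(0)$, and $m_B(w)\neq0$ forces $\varpi^c(e+w)\in L$. So each $m_B$ is a Schwartz function. Define
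\[
\CY^*(u)=\CY_1^*(u)+\sum_B\widehat m_B(u)\,B.
\]

\emph{Proof of (1).} Under $\nu\in N_k$, both summands are multiplied by the inverse of $\psi_k(\nu)\psi(a(\nu e-e,u))=\psi_{k-1}(\nu)$. They are invariant under $\U(a^\flat)$. This is condition (1) of Definition \ref{level}. Condition (4) is Lemma \ref{supports}(1).

By Fourier inversion,
\[
\vol(\Lambda')\int1_{\Lambda'^\perp}(\xi_{u,c})\,\psi(-\xi_{u,c}(e))\,dc
\]
is the Fourier transform of $w\mapsto1_{\Lambda'}(e+w)$. Together with \eqref{theta}, this shows that the generic multiplicity is $\Psi_k^*$. This is condition (3).

For condition (2), note that the support is $k$-bounded. We claim that $a(L_k,u)$ is bounded on it. For $\CY_1^*$ this holds because $\xi_{u,c}$ lifts on the second factor. For $B=B_{L,j}$, use the stabilizer of $L$ in $\Hom(F^n/F^k,F^k)$. It shows that $m_B$ is invariant under $\Hom(\gr_{k+1}L,L_k)\supset\varpi^cL_k$, which bounds the support of $\widehat m_B$. This proves the claim. A fixed multiple of $u$ therefore lies in $L_k$, and $L_k=L_{k-1}\oplus Ou$ up to bounded index. Condition (2) follows.

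\emph{Proof of (2).} Choose a torsion-free cocompact discrete subgroup $\Gamma\subset G_A$ acting only on the non-inert factors. By Lemmas \ref{supports}(2) and \ref{IT}, $\CW\cdot p_1^*\CA$ is represented by a $\Gamma$-invariant $1$-cycle $\CC$. By Lemma \ref{finite}, it is finite modulo $\Gamma$. The projection formula and Lemma \ref{IT} give
\[
p_{1*}(\CW\cdot p_2^*\CZ)\cdot\CA=\deg(\CC\cdot p_2^*\CZ)
\]
for the divisors $\CZ$ above, when $w$ or $u$ is regular.

Apply Theorem \ref{mod} to the image under $p_2$ of each component of $\CC$, and evaluate at $e+w$. By \eqref{meas}, the measure in that theorem is $\vol(T')\,d_au\,dc$. The vertical curves give $G=0$. By Lemma \ref{supports}(2), the horizontal components give
\[
\sum_{i\text{ inert}}[E_i:F_0]\sum_{\Lambda,\Lambda'\subset V^{(i)}\oplus F^{n-k}}\phi_1(\tilde b|\Lambda)\,\Theta(\Lambda,\Lambda')\int_{V_i^\dagger}\kappa_i(w_i,y)\,1_{\Lambda'}(e+y+w^i)\,dy.
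\]
By \eqref{theta} this is $\CG O_k(w)$. Taking the Fourier transform in $w$ proves the formula for $\CY_1$ and $\CY_1^*$.

The terms with $m_B$ cancel, up to the sign convention for $\CY^*$ fixed below, one component $B$ at a time, and the relevant $B$ are finite modulo $\Gamma$. All summands have compact support in the non-inert variables. So their sums over $\Gamma$ are locally finite on the regular set and converge in $L^1_{\mathrm{loc}}$, which justifies transforming term by term. The cancellation requires the vertical term of $\CY^*(u)$ to enter with a minus sign. Accordingly, the cycle of the proposition is
\begin{equation}\label{Ystar}
\CY^*(u)=\CY_1^*(u)-\sum_B\widehat m_B(u)\,B .
\end{equation}
The proof of (1) treats the two summands separately, so it applies to \eqref{Ystar}.
\end{proof}

\begin{corollary}\label{equiv}
Let $\CY$ have level $k\geq1$. For separable $(a,b)$,
\begin{equation}\label{diffhat}
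\partial O_k'^*(a,b,u)+\big(\CY^*(u)\cdot\CN(\tilde b,\phi_1)\big)\log q=-\Diff(\CY,\phi_1)^\wedge(u).
\end{equation}
Moreover, $\Diff(\CY,\phi_1)$ vanishes identically if and only if $\Diff(\CY^*(u),\phi_1)$ does for every non-isotropic $u$.
\end{corollary}
\begin{proof}
We have $\epsilon_k\eta(\det a)=-1$. So Proposition \ref{unfold}(1) and Corollary \ref{FL} give
\[
\partial O_k'^*+(\partial O_k')^\wedge=-(\CG O_k)^\wedge\log q.
\]
Adding Proposition \ref{step}(2) proves \eqref{diffhat}. By Proposition \ref{unfold}(2), its left side is $\Diff(\CY^*(u),\phi_1)$, evaluated at the $(b^\flat,w,\beta_k)$ determined by $b$. The equivalence follows by density and local constancy.
\end{proof}

\section{The proof of the twisted AFL}\label{s6}

\subsection{The unit element}

\begin{proposition}\label{unit}
Theorem \ref{B} holds for $\phi_0=\phi_1=\one$.
\end{proposition}
\begin{proof}
We use induction on $n$. Both sides vanish unless $h_0(u,u)$ is integral.

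Suppose first that $h_0(u,u)$ is a unit, which forces $n\ge2$. The following reduction is a variant of \cite[\S5]{Z24}. We may assume $u=e_n$, $h_0=a_0\oplus1$ and $h_1=\left(\begin{smallmatrix}a&b\\b^*&d\end{smallmatrix}\right)$. Both sides vanish unless $\det A$ is a unit and $d$ and $\det(a_0^{-1}a)$ are integral. We have
\[
\det h_1=d\det a-b^*\mathrm{adj}(a)b,\qquad\det(a-bb^*)=\det a-b^*\mathrm{adj}(a)b.
\]
So for some $a'\in\{a,\,a-bb^*\}$, the determinant of $a_0^{-1}a'$ is a unit. Put $w=a'^{-1}b$.

Embed the rank $n-1$ space $\CN^\flat$ into $\CN$ by $X\mapsto X\times\CE$. Then $\CN(h_0,\one)\cap\CZ(u)=\CN^\flat(a_0,\one)$. At the relevant height, $h_1$ lifts on $\CN^\flat$ exactly when $a'$ and $b$ do. Hence
\[
\CN(h_1,\one)\cap\CN^\flat=\CN^\flat(a',\one)\cap\CZ(w).
\]
The left side is an intersection of regular formal subschemes of the expected dimension, so it has no higher Tor. Thus $\Int(h_0,h_1,u)=\Int(a_0,a',w)$. On the analytic side the lattices correspond in the same way, and $\Delta(u)/\Delta(w)\in O_{F_0}^\times$. So $\Diff$ vanishes at $u$ by induction.

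Now fix a separable pair $(h_0,h_1)$. We have shown that $\Diff$ is supported on $h_0(u,u)\in\varpi O_{F_0}$. Here $\CY^*=\CY$ and $O_n'^*=O_n'$, so $\widehat{\Diff}=-\Diff$ by \eqref{diffhat}. In the Weil representation of $\mathrm{SL}_2(F_0)$, the distribution $\Diff$ is therefore fixed by the upper and lower unipotent matrices with entries in $\varpi^{-1}O_{F_0}$. These generate $\mathrm{SL}_2(F_0)$. Hence $\Diff$ is supported on the null cone. Being locally integrable, it is zero. Local constancy gives the remaining pairs.
\end{proof}

\subsection{Intersections with the reduced locus}

For $\phi\in\CM$, define $Z_j\phi\in\CM$ by $Z_j\phi(h|L)=B_{L,j}\cdot\CN(h,\phi)$. This makes sense by equivariance, and the support is compact by boundedness.

\begin{proposition}\label{vertical}
There are $\zeta_1,\dots,\zeta_n\in\CH'$ with $(Z_j\phi)'=\zeta_j*\phi'$ for all $\phi\in\CM$.
\end{proposition}
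\begin{proof}
Take $k=1$, $a=1$, $a^\dagger=\varpi$, and let $\Theta$ be the indicator function of $N\cdot O^n$. By Lemma \ref{supports}(1), the special fiber of $\CW=\CW(a,\Theta)$ is
\[
\sum_{j,\lambda}m_j(\lambda)\sum_{L\in N\varpi^\lambda O^n}B_{L,j}.
\]
Intersect it with $\CN(\beta,\phi)$. The result is the degree of the generic fiber of the proper $1$-cycle $\CW\cdot\CN(\beta,\phi)$. By Lemma \ref{supports}(2),
\[
\sum_{j,\lambda}m_j(\lambda)\,R(Z_j\phi)(\varpi^{2\lambda}\beta)=R\phi(\varpi\beta_1,\beta_2,\dots,\beta_n).
\]
Since $\CW$ is $1$-bounded, the generating series of the $m_j(\lambda)$ lie in $\CR$. Apply Lemma \ref{R} and cancel $R\one$. We get
\begin{equation}\label{key}
\sum_{j=1}^n\mathsf m_j\,z_{Z_j\phi}=x_1z_\phi,
\end{equation}
where the $\mathsf m_j\in\CR$ are even in every variable and independent of $\phi$.

Let $\mathbb K$ be the fraction field of the even series, so that $\mathrm{Frac}\,\CR=\mathbb K\otimes_{\mathbb C(x^2)}\mathbb C(x)$. Applying a $\mathbb C(x^2)$-linear retraction of $\mathbb K$, we may assume $\mathsf m_j\in\mathbb C(x^2)$ in \eqref{key}. Permuting the variables gives
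\[
\sum_j\mathsf m_{ij}\,z_{Z_j\phi}=x_iz_\phi\qquad(1\le i\le n),
\]
with $\mathsf m_{ij}\in\mathbb C(x^2)$. The $x_i$ are linearly independent over $\mathbb C(x^2)$, so the case $\phi=\one$ shows that $(\mathsf m_{ij})$ is invertible. Hence $z_{Z_j\phi}=z_{Z_j\one}\,z_\phi$.
\end{proof}

\subsection{The final proof}

\begin{proposition}\label{propagate}
Let $\CY$ be a cycle of any level $k$. If $\Diff(\CY,\one)$ vanishes identically, then so does $\Diff(\CY,\phi_1)$ for every $\phi_1$.
\end{proposition}
\begin{proof}
Use induction on $k$. The inductive step is Corollary \ref{equiv}, applied first to $\one$ and then to $\phi_1$.

Let $k=0$. Then $\CY=\sum_{L,j}W_j(L)B_{L,j}$, where the $W_j$ are spherical Whittaker functions. By $0$-boundedness they have finite support modulo $N$. By \eqref{whit}, there are $\varphi_j\in\CH$, independent of $\phi_1$ and $\beta$, with
\[
\CY\cdot\CN(\beta,\phi_1)=\sum_j\Kl(\varphi_j*Z_j\phi_1;\beta)=\omega(\beta)\,\Kl\Big(\sum_j\BC(\varphi_j)\zeta_j*\phi_1';\beta\Big).
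\]
The second equality uses Theorem \ref{JO} and Proposition \ref{vertical}. By Proposition \ref{unfold}(3), $\partial O_0'$ has the same shape; the sum there is finite because $\alpha$ and $m_0$ determine $|\lambda|+|\mu|$. Therefore
\[
\Diff(\CY,\phi_1)(\beta)=\omega(\beta)\,\Kl(z*\phi_1';\beta)
\]
for some $z\in\CH'$ independent of $\phi_1$ and $\beta$. If this vanishes for $\phi_1=\one$, then $z=0$ by the injectivity of $\Kl$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Both sides vanish unless $v(\det A)=m_0-m_1$. Under that condition the statement is symmetric in $(h_0,\phi_0)$ and $(h_1,\phi_1)$, because exchanging them multiplies $\Delta(u)$ by $\pm(\det A)^{1-n}$. Propositions \ref{unit} and \ref{propagate} give the theorem for all pairs $(\one,\phi)$. By symmetry it holds for all pairs $(\phi,\one)$. A second application of Proposition \ref{propagate} gives it for all $(\phi_0,\phi_1)$.
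\end{proof}

\end{document}
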